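# The Vafa–Witten formula for rank two sheaves, via elliptic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula of Vafa–Witten and Göttsche–Kool for the virtual Euler characteristics and $\chi_y$-genera of moduli spaces of rank two stable sheaves on any surface with $b_1=0$ and $p_g>0$. We also prove the Göttsche–Kool cobordism conjecture and the Göttsche–Kool–Williams Verlinde formula for these spaces. The proofs show that elliptic surfaces and their blow-ups determine the invariants of all such surfaces.

## 1. Results

Let $S$ be a smooth complex projective surface with $b_1=0$ and $p_g>0$. Put $K=K_S$ and $\chi=\chi(\mathcal O_S)$. Let $M$ be the moduli space of Gieseker $H$-stable rank two sheaves with Chern classes $c,c_2$. We always assume that there are no strictly semistable sheaves with these classes. Then $M$ is projective and has a virtual class of dimension
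$$d=4c_2-c^2-3\chi .$$
Write $\mu(\alpha)=\pi_*\big((c_2(\mathcal E)-\tfrac14c_1(\mathcal E)^2)\,\alpha\big)$, where $\mathcal E$ is a possibly twisted universal sheaf and $\pi$ is projection along $S$. Seiberg–Witten invariants $SW(a)$ are indexed so that $SW(0)=1$, and we put $a'=K-a$.

**Theorem A.** *The normalized virtual genus $y^{-d/2}\chi^{\rm vir}_{-y}(M)$ is the coefficient of $x^d$ in*
$$4\Big(\frac{\mathsf A}{2}\Big)^{\chi}\Big(\frac{2}{\mathsf B(x)}\Big)^{K^2}\sum_a SW(a)(-1)^{ca}\Big(\frac{\mathsf B(x)}{\mathsf B(-x)}\Big)^{aK},$$
*where*
$$\mathsf A=\prod_{n\ge1}\frac1{(1-x^{2n})^{10}(1-x^{2n}y)(1-x^{2n}y^{-1})},\qquad \mathsf B=\frac{\sum_{n\in\mathbb Z}x^{n^2}y^{n/2}}{\prod_{n\ge1}(1-x^{4n})^2}.\tag{1}$$

This is the main conjecture of Göttsche–Kool [GK1], in its form for arbitrary basic classes. At $y=1$ it is the instanton part of the formula predicted by Vafa–Witten [VW, (5.38)] and Dijkgraaf–Park–Schroers [DPS, (6.1)]. Arbesfeld–Kool–Laarakker [AKL] proved the remaining, vertical part when $H_1(S,\mathbb Z)=0$. For those surfaces, the two results determine the $SU(2)$ invariants of Tanaka–Thomas [TT] whenever there are no strictly semistable Higgs pairs.

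More generally, let $\lambda_1,\lambda_2,\dots$ be indeterminates. Put $h(u)=\exp\sum_{k\ge1}\lambda_ku^k/k!$, and let $h(V)=\exp\sum\lambda_k\mathrm{ch}_k(V)$ be the associated multiplicative class. For $L\in \mathrm{NS}(S)_{\mathbb C}$ and $p\in\mathbb C$, put
$$I_d(c)=\int_{[M]^{\rm vir}}h(T^{\rm vir})\,e^{\mu(L+p\,\mathrm{pt})}.$$
Set $I_d(c)=0$ if $d\not\equiv-c^2-3\chi \pmod 4$.

**Theorem B.** *There are universal series $\mathsf A,\mathsf B\in1+x\mathbb Q[\lambda][[x]]$ and $\mathsf P,\mathsf Q,\mathsf U\in x\mathbb Q[\lambda][[x]]$ such that $I_d(c)$ is the coefficient of $x^d$ in*
$$4\Big(\frac{\mathsf A}2\Big)^{\chi}2^{K^2}e^{\mathsf QL^2+\mathsf Up}\sum_aSW(a)(-1)^{ca}\,\frac{e^{\mathsf P(-x)La+\mathsf P(x)La'}}{\mathsf B(-x)^{a^2}\,\mathsf B(x)^{a'^2}}.\tag{2}$$
*Moreover $\mathsf A^2=\sum_n x^{2n}\int_{K3^{[n]}}h(T_{K3^{[n]}})$.*

The case $L=0$, $p=0$ proves the cobordism conjecture [GK2, Conj. 1.2].

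**Theorem C.** *The twisted genus $y^{-d/2}\chi^{\rm vir}_{-y}(M,\mu(L))$ is the coefficient of $x^d$ in (2), with $p=0$, with $\mathsf A,\mathsf B$ as in (1), and with*
$$\mathsf Q=\sum_{n,k\ge1}\frac{n^2}{2k}(y^k-2+y^{-k})x^{2nk},$$
$$\mathsf P=\sum_{n,k\ge1}\frac nk(y^k-y^{-k})x^{2nk}+\sum_{n,k\ge1\ \mathrm{odd}}\frac nk(y^{-k/2}-y^{k/2})x^{nk}.$$

This is [GKW, Conj. 1.2]. As shown there, it implies the Verlinde formula for $K$-theoretic Donaldson invariants [GKW, Conj. 1.1] and the Göttsche–Nakajima conjecture in the appendix of [GK1].

**Previous results.** On elliptic surfaces, with rank and fibre degree coprime, the moduli spaces are birational to Hilbert schemes (Friedman [F], Bridgeland [Br]). Yoshioka [Y] showed that they have the same Hodge numbers. Göttsche [G] proved Theorem C for K3 surfaces, and Kuhn–Leigh–Tanaka [KLT] proved the blow-up formula predicted by Theorem A.

For surfaces of general type, the three conjectures were, to my knowledge, verified only to finite order in examples. The case $h=1$ of (2) is Witten's conjecture, proved for these surfaces by Göttsche–Nakajima–Yoshioka [GNY]. Joyce [J] has announced a structure theorem in all ranks with undetermined universal functions. We do not use it.

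**Method.** Mochizuki's formula expresses $I_d(c)$ as a residue of a product of unknown universal series. On an elliptic surface, twisting by the fibre class makes the coefficients of this product periodic. This forces the series to be algebraic, order by order in $x$. On an arbitrary surface we can then move the residue to a simple pole, where the elliptic surfaces evaluate it.

Moving the residue, and discarding an extra pole by twist invariance, are ideas of [GNY], who had an explicit Seiberg–Witten curve. Determining universal coefficients from blown-up examples is the method of Feehan–Leness [FL]. As I recall, periodicity under twisting also figures in Joyce's announcement.

## 2. Results used

Twisting by a line bundle $\gamma$ gives $I_d(c+2\gamma)=I_d(c)$ if $cH$ is odd or $\gamma\in\mathbb ZH$.

**(I) Seiberg–Witten invariants** ([FM], [Mo, §6.3], summarized in [GNY, §2]). There are finitely many basic classes. They are effective and satisfy $a^2=aK$ and $SW(a')=(-1)^\chi SW(a)$. On a blow-up with exceptional curve $E$, the basic classes are $a$ and $a+E$, both with invariant $SW(a)$.

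For $\chi\ge2$, let $X_\chi\to\mathbb P^1$ be a general Weierstrass surface with $\chi(\mathcal O)=\chi$, section $\Sigma$ and fibre $f$. Then $K=(\chi-2)f$, and the nonzero invariants are $SW(if)=(-1)^i\binom{\chi-2}i$.

**(II) Elliptic surfaces** ([Y, §§4.2, 6.3]). On $X_\chi$, let $cf$ be odd and $d\ge0$, and let the ray of $H$ be sufficiently close to that of $f$. Then $M$ is unobstructed and has the Hodge numbers of $X_\chi^{[d/2]}$. By [GS], the normalized $\chi_y$-genera of these Hilbert schemes have generating series $\mathsf A^\chi$, with $\mathsf A$ as in (1).

**(III) Blow-ups** ([KLT, Thm. 1.4]). Let $cH$ be odd. Pass to a one-point blow-up, with class $c-kE$ and polarization $H-\varepsilon E$, where $\varepsilon$ is small depending on $d$. This multiplies $\sum_d y^{-d/2}\chi_{-y}^{\rm vir}(M)x^d$ by the part of $\mathsf B$ in (1) whose exponents of $x$ have the parity of $k$.

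**(IV) Mochizuki's formula** ([Mo, Thm. 1.4.6], normalized as in [GK1, Thm. 2.3, Rem. 2.4]). Put $b=c-a$ and $m=b-a$. Let $\mathfrak t$ be a character of a trivially acting $\mathbb C^*$, with first Chern class $t$. On $S^{[n_1]}\times S^{[n_2]}\times S$, put $\mathcal E=\mathcal I_1(a)\oplus\mathcal I_2(b)\mathfrak t$, where the $\mathcal I_i$ are the universal ideal sheaves, and use it to define $\mu$.

Let $T$ be the tangent bundle of $S^{[n_1]}\times S^{[n_2]}$, and let $\mathcal N$ be the moving part of $-R\mathcal Hom_\pi(\mathcal E,\mathcal E)$. Put $\mathcal V=\mathcal O(a)^{[n_1]}\oplus\mathcal O(b)^{[n_2]}\mathfrak t$ and $n=n_1+n_2$. Suppose
$$(c-2K)H>0,\qquad N:=\tfrac14(c^2-2cK+5\chi-d)>0.\tag{3}$$
Then, with $\mathrm{eu}$ the equivariant Euler class,
$$I_d(c)=-2^{1-N}\sum_aSW(a)\sum_{n_1+n_2=c_2-ab}[t^0]\int\frac{h(T+\mathcal N)\,e^{\mu(L+p\,\mathrm{pt})}\,\mathrm{eu}(\mathcal V)}{t^{\,n-\chi}\,\mathrm{eu}(\mathcal N)}.$$
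Here $N$ is the Euler characteristic of the sheaves in $M$. Mochizuki's slope conditions hold, and every basic class occurs in his sum, because $aH\le KH<cH/2$.

## 3. The universal series

Put $\mathcal E_0=\mathcal O(a)\oplus\mathcal O(b)\mathfrak t$. Define the $K$-theory class $\mathcal H=\mathcal E_0^\vee\otimes\mathcal E_0-\mathcal E^\vee\otimes\mathcal E$, and set
$$\nu_k(\alpha)=\pi_*(\mathrm{ch}_{2k+2}(\mathcal H)\,\alpha),\qquad \nu=\nu_0/4 .$$
Write $\chi(m)=\chi(\mathcal O(m))$. Then $\pi_!\mathcal H=T+\mathcal N^\circ$, where $\mathcal N^\circ=\mathcal N+\chi(m)\mathfrak t+\chi(-m)\mathfrak t^{-1}$ has rank $2n$. Also
$$\mu(L+p\,\mathrm{pt})=\nu(L+p\,\mathrm{pt})-\tfrac t2\,mL-\tfrac p4t^2.$$
On any smooth projective surface define
$$Z=\sum_{n_1,n_2}q^n\int\frac{h(\pi_!\mathcal H)\,e^{\nu(L+p\,\mathrm{pt})}\,\mathrm{eu}(\mathcal V)}{\mathrm{eu}(\mathcal N^\circ)}.$$

By [EGL], its coefficients are universal polynomials in $\chi$, $p$ and the intersection numbers of $a,c,K,L$. It is multiplicative under disjoint unions. Hence **$\log Z$ is a universal linear form in these numbers**, and it is determined by toric surfaces. This is the standard argument of [GK1, Prop. 3.3], [GK2, §5] and [GKW, §2.3]. It covers $\nu(\mathrm{pt})$, which is $\mathrm{ch}_2$ of the tautological class of a skyscraper sheaf.

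The degree $i$ part of $h(\pi_!\mathcal H)e^{\nu(L+p\,\mathrm{pt})}$ contributes a multiple of $q^nt^{i-3n}$. So the substitution
$$x=\Lambda t,\qquad q=2x^4/t=2\Lambda^4t^3$$
makes $Z$ a power series in $\Lambda^4,t$. Put
$$\omega_a=(-1)^{\chi(-m)}2^{-\chi(a)-\chi(b)}\Lambda^{-m^2-3\chi}\,h(t)^{-\chi(m)}h(-t)^{-\chi(-m)}e^{-t\,mL/2-pt^2/4}\,Z .$$
Since $d=4n-m^2-3\chi$ and $N=\chi(a)+\chi(b)-n$, formula (IV) reads
$$I_d(c)=-2\,[\Lambda^dt^d]\sum_aSW(a)\,\omega_a .$$

Let $j=c(c-K)$, an even integer. If $a^2=aK$, then
$$m^2=j-3ca+ca'+4a^2,$$
$$\chi(-m)=\chi+\tfrac j2-ca+ca'+a^2,\qquad \chi(a)+\chi(b)=2\chi+\tfrac j2-ca+a^2 .$$
Therefore there are universal series such that
$$\omega_a=z^{-j}\,Y^\chi\, V_1^{ca}V_2^{ca'}W_1^{-a^2}W_2^{-a'^2}\,e^{QL^2+P_0cL+P_1aL+P_2a'L+Up}.$$
Write $F\sim F'$ if $F/F'$ is a power series in $\Lambda^4,t$ with constant term $1$. Then
$$\begin{gathered}z\sim\sqrt{-2}\,\Lambda,\qquad Y\sim-\tfrac14\Lambda^{-3},\qquad V_1\sim-2\Lambda^3,\qquad V_2\sim-\Lambda^{-1},\\ W_1\sim-2\Lambda^4,\qquad W_2\sim1,\qquad P_0\sim-t/2 .\end{gathered}\tag{4}$$
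The $P_i$, $Q$ and $U$ are power series in $\Lambda^4,t$. The $P_i$ are divisible by $t$, and $Q,U$ by $t^2$.

On a K3 surface, $T+\mathcal N$ is self-dual by Serre duality, so $h(T+\mathcal N)$ has only terms of even degree. Thus $\omega_0$ is invariant under $(t,L)\mapsto(-t,-L)$ at fixed $\Lambda$. Varying $c$ and $L$ shows that $z,Y$ are even in $t$ and that $P_0$ is odd in $t$.

**Change of variables.** We now use $z$ and $x$ as coordinates. By (4), power series in $\Lambda^4,t$ are the same as power series in $z^4,x/z$. So all our series lie in $\mathbb C((z))[[x]]$. Here and below the $\lambda_k$ are suppressed: $R[[x]]$ means $R[\lambda][[x]]$.

Let $J=z\partial_z\log\Lambda$ at fixed $x$. Then $[\Lambda^dt^d]F=[x^dz^0]FJ$. Indeed, for $F=x^i\Lambda^k$ with $k\neq0$, the series $FJ=z\partial_zF/k$ has no $z^0$ term, and neither has $J-1=z\partial_z\log(\Lambda/z)$.

Put $\rho=-2Y^2J\sim z^{-6}$ and
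$$G(S,c)=Y^{\chi-2}\sum_aSW(a)\,V_1^{ca}V_2^{ca'}W_1^{-a^2}W_2^{-a'^2}e^{QL^2+P_0cL+P_1aL+P_2a'L+Up}.$$
Under the conditions (3), we obtain
$$I_d(c)=[x^dz^j]\ \rho\,G(S,c).\tag{5}$$
At fixed $x$, the series $\rho$ is even in $z$ and $P_0$ is odd in $z$. By (4), a monomial $x^dz^i$ occurs in $\rho\, G(S,c)$ only if
$$d+i\equiv-cK-3\chi\pmod4.\tag{6}$$

## 4. Periodicity on elliptic surfaces

Let $S$ be the blow-up of $X_\chi$ at $r\ge0$ distinct points. Take
$$c=\Sigma+nf-\sum k_iE_i,\qquad L=l_0f+\sum l_iE_i .$$
By (I),
$$G(S,c)=D^{\chi-2}e^{l_0P_0+pU}\prod_{i=1}^rB_{k_i}(l_i),\tag{7}$$
where
$$D=Y(V_2-V_1),\qquad B_k(l)=e^{klP_0-l^2Q}\big(W_1V_1^ke^{-lP_1}+W_2V_2^ke^{-lP_2}\big).$$
Write $B_k=B_k(0)$. Call the series (7) *test series*. They are closed under multiplication.

The key point is that (7) and $\kappa:=cK=\chi-2+\sum k_i$ are independent of $n$, while $j$ runs through all even integers as $n$ varies.

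**Lemma 1.** *Let $G$ be a test series, let $d\ge0$, and let $j$ be even.*

1. *If $j>d+\kappa-5\chi$, then $[x^dz^j]\rho G=[x^dz^{j+4}]\rho G$.*
2. *For each $k$ and all $j\gg0$, we have $[x^dz^j]\,\rho G\,(B_k-z^2B_{k-2})=0$.*
3. *If $j>\kappa-5\chi$ and $j\equiv-\kappa-3\chi \pmod 4$, then $[x^0z^j]\rho G$ is $1$ when all $k_i$ are even, and $0$ otherwise.*

*Proof.* Fix a bound on $d$ and finitely many tuples $(k_i)$. Put
$$H_0=2\Sigma+\gamma_0f,\qquad H_i=\gamma_iH_{i-1}-2E_i,\qquad H=H_r,$$
with the $\gamma_i$ odd and chosen successively large. Then $cH_i$ is odd at every stage.

The inequality $N>0$ is $j>d+\kappa-5\chi$, and it bounds $n$ from below. So we can arrange that $(c-2K)H>0$ whenever $N>0$. Only finitely many classes $c$ modulo $2$ occur, so we can also arrange that (II) and (III) apply at each stage.

By (5), the coefficients in the stated range are the invariants $I_d(c)$. Replacing $c$ by $c+2f$ increases $j$ by $4$, which proves part 1. If $cE=k$, replacing $c$ by $c+2E$ changes $k$ to $k-2$ and $j$ to $j+4k-2$. Together with part 1, this proves part 2. Part 3 is the case $d=0$ of (II) and (III). ∎

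**Lemma 2.** *Modulo $x$,*
$$\rho\equiv\frac{z^{-6}}{1-z^4},\quad D\equiv z^{-4},\quad B_0\equiv1,\quad B_{-2}\equiv z^{-2},\quad B_{-1}\equiv0,\quad B_1^2\equiv-2z^{-2}(1-z^4).$$

*Proof.* By (4), $\rho G|_{x=0}$ lies in $z^{j_0}\mathbb C[[z^4]]$, with $j_0$ as in the table.

| $G$ | $1$ | $D$ | $B_0$ | $B_{-2}$ | $B_{-1}^2$ | $B_1^2$ |
|---|---|---|---|---|---|---|
| $j_0$ | $-6$ | $-10$ | $-6$ | $-8$ | $-4$ | $-8$ |
| $\kappa-5\chi$ | $-10$ | $-14$ | $-10$ | $-12$ | $-12$ | $-8$ |
| value in Lemma 1(3) | $1$ | $1$ | $1$ | $1$ | $0$ | $0$ |

Lemma 1(3) determines every coefficient except that of $z^{-8}$ in $\rho B_1^2$. That coefficient is $-2$ by (4). ∎

## 5. Algebraicity

Inside $\mathbb C((z))$ put
$$w=z\sqrt{1-z^4},\qquad v=z\sqrt{1-3z^4},$$
$$R=\mathbb C[z^{\pm2}],\qquad R_1=R[w],\qquad R_2=R[w,v,v^{-1}].$$
The ring $R[w,v]$ is free over $R$ with basis $1,w,v,wv$. Let $\iota$ be the involution of $R_2$ that fixes $R_1$ and sends $v$ to $-v$.

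Let $F\mapsto\overline F$ be the homomorphism $R_2[[x]]\to\mathbb C[[x]]$ given by
$$z^2\mapsto1,\qquad w\mapsto0,\qquad v\mapsto\pm\sqrt{-2}.$$
The sign is chosen in Proposition 4. Superscripts "ev" and "odd" refer to parity in $z$.

**Proposition 3.** *The series $\sigma=(1-z^4)\rho$ is a unit of $R[[x]]$. Every test series lies in $R_1[[x]]$. Moreover $\overline B_k=\overline B_{k-2}$ for all $k$.*

*Proof.* Since $\rho$ is even, Lemma 1(1) gives $\sigma G^{\rm ev}\in R[[x]]$ for every test series $G$. Taking $G=1$ and using Lemma 2 shows that $\sigma$ is a unit. Hence $G^{\rm ev}\in R[[x]]$. Lemma 1(2) now gives
$$\big(G\,(B_k-z^2B_{k-2})\big)^{\rm ev}\in w^2R[[x]].\tag{8}$$
Put $C=B_1-z^2B_{-1}$. Applying (8) to $G$ and to $1$,
$$G^{\rm odd}C^{\rm odd}=(GC)^{\rm ev}-G^{\rm ev}C^{\rm ev}\in w^2R[[x]].\tag{9}$$
By linearity, $(C^{\rm odd}/w)^2\in R[[x]]$. By Lemma 2 its constant term is $-2z^{-4}$, the square of a unit of $R$. Taking the square root shows that $C^{\rm odd}/w$ is a unit of $R[[x]]$. Then (9) gives $G^{\rm odd}\in wR[[x]]$. The last assertion is (8) for $G=1$. ∎

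The evaluation has a geometric meaning. The coefficient $[x^d]\,\overline\sigma\,\overline G$ is the sum of the eventual values of $[x^dz^j]\rho G$ on the two even classes modulo $4$. So, for the surfaces and polarizations of Lemma 1,
$$[x^d]\ \overline\sigma\,\overline G=I_d(c)+I_d(c+f).\tag{10}$$

**Proposition 4.**

1. *The series $V_i,W_i,Y$ are units of $R_2[[x]]$, and $P_i,Q,U\in R_2[[x]]$.*
2. *The involution $\iota$ exchanges $V_1,W_1,P_1$ with $V_2,W_2,P_2$. It negates $Y$ and fixes $P_0,Q,U$.*
3. *The constant terms $V_i|_{x=0}$ are units of $R[w,v]$.*
4. *For one choice of the sign of $\overline v$, we have $\overline V_1=-1$, $\overline V_2=1$ and $\overline P_0=0$.*

*Proof.* Put $s_1=V_1+V_2$, $s_2=V_1V_2$ and $\delta=B_0B_{-2}-B_{-1}^2$. By Lemma 2, $\delta$ is a unit of $R_1[[x]]$. The recurrence $B_{k+1}=s_1B_k-s_2B_{k-1}$ gives
$$s_1=\frac{B_1B_{-2}-B_0B_{-1}}\delta,\qquad s_2=\frac{B_1B_{-1}-B_0^2}\delta .$$
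Thus $s_1,s_2\in R_1[[x]]$, with $\overline s_1=0$ and $\overline s_2=-1$. Modulo $x$ we have $s_2\equiv-z^2$ and
$$(V_2-V_1)^2=s_1^2-4s_2\equiv-2z^{-4}v^2 .$$
Taking the square root, $V_2-V_1$ is a unit of $R_2[[x]]$ negated by $\iota$. All assertions about the $V_i$ follow. Those about $Y=D/(V_2-V_1)$ follow because $D$ is a unit of $R_1[[x]]$.

Taking logarithms of the test series $e^{P_0}$ and $e^U$ gives $P_0,U\in R_1[[x]]$. As $P_0$ is odd in $z$, it lies in $xwR[[x]]$. Hence $\overline P_0=0$.

Finally, put $W_i(l)=W_ie^{-l^2Q-lP_i}$. Then
$$W_2(l)=\frac{e^{-lP_0}B_1(l)-V_1B_0(l)}{V_2-V_1},$$
and $W_1(l)$ is given by exchanging $V_1$ and $V_2$. So these series lie in $R_2[[x]]$ and are exchanged by $\iota$. The identity $\delta=W_1W_2(V_2-V_1)^2/s_2^2$ shows that the $W_i$ are units. Taking $\log(W_i(l)/W_i)$ for $l=\pm1$ proves the assertions about $Q,P_1,P_2$. ∎

## 6. Arbitrary surfaces, and the proof of Theorem A

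**Proposition 5.** *For every $S,H,c,c_2$ as in §1,*
$$I_d(c)=[x^d]\ \overline\sigma\ \overline{G(S,c)} .$$

*Proof.* We may give the $\lambda_k$ complex values. Put
$$c^{(k)}=c+2kH,\qquad j_k=c^{(k)}(c^{(k)}-K)=4H^2k^2+O(k).$$
For $k\gg0$ the conditions (3) hold for $c^{(k)}$. Hence
$$I_d(c)=[z^{j_k}]F_k,\qquad\text{where } F_k=[x^d]\,\rho\,G(S,c^{(k)})^{\rm ev}.$$

By Proposition 4(2) and $SW(a')=(-1)^\chi SW(a)$, the series $G(S,c^{(k)})$ is $\iota$-invariant. So it lies in $R_1[v^{-2}][[x]]$, and its even part lies in $R[v^{-2}][[x]]$. By (6), $z^{-j_k}F_k$ is therefore a rational function of $\zeta=z^4$. The form
$$\eta_k=z^{-j_k}F_k\,\frac{d\zeta}\zeta$$
has poles only at $\zeta=0,1,\frac13,\infty$. We compute its residues.

*At $0$* the residue is $I_d(c)$.

*At $1$* the pole is at most simple, with residue $-[x^d]\,\overline\sigma\,\overline{G(S,c^{(k)})}$. By Proposition 4(4), this is independent of $k$.

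For the other two points, write $V_i$ as $V_i|_{x=0}$ times the exponential of a series divisible by $x$. Recall that $P_0$ is also divisible by $x$. The even part of an $\iota$-invariant series is its average under $w\mapsto-w$. Hence $F_k$ is a finite sum of terms
$$g^k\,k^i\,\phi,\qquad g\in R[w,v]^\times,\quad\phi\in\mathbb C(z^2,w,v),$$
with $g,i,\phi$ independent of $k$. We can compute residues, up to ramification indices, on the compact curve with function field $\mathbb C(z^2,w,v)$.

*At $\infty$* these terms have poles of order $O(k)$, while $j_k$ grows quadratically. So the residue vanishes for $k\gg0$.

*At $\frac13$*, choose a point of the curve where $z^2=3^{-1/2}$. Each $g$ is regular and nonzero there, with value $g_0$, say. The Taylor coefficients of $(g/g_0)^k(\sqrt3z^2)^{-j_k/2}$ are polynomials in $k$. So the residue is $3^{j_k/4}\epsilon(k)$, where $\epsilon(k)$ is a finite sum of polynomials in $k$ times exponentials $g_0^k$.

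By the residue theorem, $3^{j_k/4}\epsilon(k)$ is constant for $k\gg0$. Thus $\epsilon(k)$ decays faster than every exponential. The series $\sum_k\epsilon(k)s^k$ is then both rational and entire, so it is a polynomial. Hence $\epsilon(k)=0$ for $k\gg0$, and the residues at $0$ and $1$ sum to zero. ∎

Define $\mathsf B=2\overline W_2$, $\mathsf P=\overline P_2$, $\mathsf Q=\overline Q$ and $\mathsf U=\overline U$. Proposition 4(4) gives $\overline Y=\overline D/2$ and
$$\overline{B_0(l)}+\overline{B_1(l)}=\mathsf B\,e^{-l^2\mathsf Q-l\mathsf P},\qquad \overline{B_0(l)}-\overline{B_1(l)}=2\overline W_1e^{-l^2\mathsf Q-l\overline P_1}.\tag{11}$$
By (4), $\overline{B_k(l)}$ has the parity of $k$ as a series in $x$. Hence $2\overline W_1=\mathsf B(-x)$ and $\overline P_1=\mathsf P(-x)$, and $\mathsf Q$ is even. Proposition 5 now becomes the following statement.

**Corollary 6.** *Formula (2) holds with $4(\mathsf A/2)^\chi$ replaced by $\overline\sigma\,(\overline D/2)^{\chi-2}$.*

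These series have rational coefficients by (10). By Lemma 2, $\overline\sigma$, $\overline D$ and $\mathsf B$ have constant term $1$.

**Proof of Theorem A.** Define $\lambda_k(y)$ for $k\ge0$ by
$$\exp\sum_{k\ge0}\lambda_k(y)\frac{u^k}{k!}=y^{-1/2}\,\frac{u(1-ye^{-u})}{1-e^{-u}}=\frac{u}{\sinh(u/2)}\,\sinh\frac{u-\log y}2 .\tag{12}$$
By virtual Riemann–Roch [FG], the substitution
$$\lambda_k\mapsto\lambda_k(y),\qquad x\mapsto e^{\lambda_0(y)}x=(y^{-1/2}-y^{1/2})\,x\tag{13}$$
turns $I_d(c)\,x^d$ into $y^{-d/2}\chi^{\rm vir}_{-y}(M,\mu(L))\,x^d$ when $p=0$.

Take $L=0$ and $p=0$. By (10) and (II) for $X_2$ and $X_3$, the series $\overline\sigma$ and $\overline\sigma\overline D$ become $\mathsf A^2$ and $\mathsf A^3$, with $\mathsf A$ as in (1). By (10) and (III) for the blow-up of $X_2$, the series $\overline B_0+\overline B_1$ becomes $\mathsf B$ as in (1). Apply Corollary 6, using $a^2=aK$ and $a'^2=K^2-aK$. ∎

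## 7. Differential identities, and the proof of Theorem B

In the coordinates $x,t,\lambda$, put $\partial_0=x\,\partial/\partial x$ and $\partial_k=\partial/\partial\lambda_k$ for $k\ge1$.

**Lemma 7.** *In the coordinates $q,t$, we have $2Q=q\,\partial U/\partial q$ and $P_0=\partial U/\partial t$. For all $k\geq0$,*
$$\partial_0\partial_{2k+1}\log W_2=\partial_1\partial_{2k}\log W_2 .$$

*Proof.* It suffices to prove the corresponding identities for $\log Z$ on toric surfaces. Insert $e^{s\phi+s'\psi}$ into the integrand of $Z$. Let $\langle\phi\rangle$ and $\langle\phi,\psi\rangle$ be the derivatives $\partial_s\log Z$ and $\partial_s\partial_{s'}\log Z$ at $s=s'=0$.

Lift all classes equivariantly and localize. Then $Z$ is a product over the torus-fixed points $o\in S$. Also $\nu_k(\alpha)$ restricts to $\sum_o\alpha|_o\,\nu_{k,o}$, where $\nu_{k,o}$ depends only on the two monomial ideals at $o$. Thus $\langle\nu_i(\alpha),\nu_k(\beta)\rangle$ is a sum of terms $(\alpha\beta)|_o$ times series independent of $\alpha,\beta$. In the nonequivariant limit this gives
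$$\langle\nu_i(\alpha),\nu_k(\beta)\rangle=\langle\nu_i(1),\nu_k(\alpha\beta)\rangle.\tag{14}$$
Take $i=k=0$ and divisor classes $\alpha,\beta$. Since $\nu(1)=n$, we get the first identity.

Now take $a=0$ and $c=\gamma\alpha$. The factor at $o$ depends on $\gamma$ and $t$ only through $t+\gamma\alpha|_o$. In each order in $q$ and the toric parameters it is polynomial in $\gamma$. Hence $\partial_\gamma\langle\nu(\beta)\rangle=\partial_t\langle\nu(\alpha\beta)\rangle$. This says $P_0+t/2=\partial_t(U+t^2/4)$, which is the second identity.

The last identity is trivial for $k=0$. Since $\mathcal H$ is self-dual, Grothendieck–Riemann–Roch gives
$$\mathrm{ch}_{2k+1}(\pi_!\mathcal H)=-\tfrac12\nu_k(K),\qquad \mathrm{ch}_{2k}(\pi_!\mathcal H)=\nu_k(1)+\nu_{k-1}(\mathrm{td}_2S),$$
with $\nu_{-1}=0$. The operator $\partial_i$ inserts $\mathrm{ch}_i(\pi_!\mathcal H)$ into $Z$, also for $i=0$. So the identity follows from (14) and $K\cdot\mathrm{td}_2S=0$. ∎

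**Proposition 8.** *We have $\overline\sigma=\overline D^{\,2}$, and for all $k\geq 0$,*
$$\partial_0\partial_{2k+1}\log\mathsf B=\partial_1\partial_{2k}\log\mathsf B.\tag{15}$$

*Proof.* Put $\vartheta=(1-z^4)z\partial_z$ at fixed $x$. Checking on $z^2,w,v$ shows that $\vartheta$ preserves $R_2[[x]]$ and that $\overline{\vartheta F}=0$ for all $F$ in this ring. We have
$$\vartheta\log w=1-3z^4,\qquad\vartheta\log\Lambda=(1-z^4)J=-\frac{\sigma}{2Y^2}\in R_2[[x]]^\times .\tag{16}$$

We first show that $w/\Lambda$ is a unit of $R_2[[x]]$. Since $P_0\in xwR[[x]]$, the coefficient $[x^2]\rho P_0^2$ is a Laurent polynomial. Lemma 1(1), applied to $e^{l_0P_0}$, shows that its coefficients are periodic for $j>-8$. So they vanish there, and (4) gives $[x^2]\rho P_0^2=-\frac12z^{-8}$. Therefore $P_0/(xw)$ is a unit of $R[[x]]$.

At fixed $x$ we have $dq/q=-dt/t=d\Lambda/\Lambda$. Lemma 7 therefore gives
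$$tP_0=2Q-\frac{\vartheta U}{\vartheta\log\Lambda}\in x^2R_2[[x]].$$
Hence $w/\Lambda=wt/x\in R_2[[x]]$. Modulo $x$, Lemma 2 and the formula for $(V_2-V_1)^2$ give $-\sigma/(2Y^2)\equiv1-3z^4$. By (16), $w/\Lambda$ is a nonzero constant modulo $x$, so it is a unit.

It follows that $\vartheta\log(w/\Lambda)$ evaluates to zero. By (16), this says $\overline\sigma=4\overline Y^2=\overline D^{\,2}$.

Let $\partial_k'$ be the analogue of $\partial_k$ at fixed $z$ instead of fixed $t$. Then
$$\partial_k=\partial_k'+\frac{\partial'_k\log t}{\vartheta\log\Lambda}\,\vartheta .$$
The fraction lies in $R_2[[x]]$, because $t$ is $x/w$ times a unit. So $\partial_k$ preserves $R_2[[x]]$ and $\overline{\partial_kF}=\partial_k\overline F$. Now (15) follows from Lemma 7. ∎

**Proof of Theorem B.** Put $\mathsf A=\overline D$ in Corollary 6 and use $\overline\sigma=\mathsf A^2$. By (10), $\overline\sigma$ is the generating series of $\int_Mh(T_M)$ for the K3 surface $X_2$. These moduli spaces are deformation equivalent to Hilbert schemes of points on a K3 surface [Y2, Thm. 8.1]. ∎

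## 8. Proof of Theorem C

Put $\beta=\log\mathsf B$. Its $x^d$-coefficient is homogeneous of weight $d$, where $\lambda_k$ has weight $k$. Superscripts $+$ and $-$ denote even and odd parts in $x$.

Grothendieck–Riemann–Roch gives $c_1(T^{\rm vir})=-2\mu(K)$. So adding $s$ to $\lambda_1$ has the same effect as adding $-2sK$ to $L$. Apply this to the one-point blow-up of $X_2$, where $K=E$. By (10) and (11), $\beta$ changes to $\beta+2s\mathsf P-4s^2\mathsf Q$. Hence
$$\partial_1\beta=2\mathsf P,\qquad\partial_1\mathsf P=-4\mathsf Q,\qquad\partial_1^3\beta=0 .$$
By (15),
$$\partial_0^3\,\partial_{2i+1}\partial_{2j+1}\partial_{2k+1}\beta=\partial_{2i}\partial_{2j}\partial_{2k}\,\partial_1^3\beta=0 .$$
Since $\beta$ has no constant term, it has degree at most two in the variables $\lambda_1,\lambda_3,\dots$. By homogeneity, $\beta^-$ and $\mathsf P^+$ are linear forms in these variables, while $\mathsf P^-$ and $\mathsf Q$ do not involve them.

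Put $\mathcal D=\sum_{k\ge0}\lambda_{2k+1}\partial_{2k}$. Euler's identity for these linear forms, combined with (15), gives
$$\partial_0\beta^-=\mathcal D\partial_1\beta^-=2\mathcal D\mathsf P^-,\qquad\partial_0\mathsf P^+=\mathcal D\partial_1\mathsf P^+=-4\mathcal D\mathsf Q .$$

Now specialize by (13). From (12), $-y\partial_y\lambda_{2k}(y)=\lambda_{2k+1}(y)$ for all $k\ge0$. So $\mathcal D$ acts on $\mathsf P^-$ and $\mathsf Q$ as $-y\partial_y$, and
$$x\partial_x\beta^-=-2y\partial_y\mathsf P^-,\qquad x\partial_x\mathsf P^+=4y\partial_y\mathsf Q .\tag{17}$$

Theorem C holds for K3 surfaces [G] (see also [GKW, §1.3]). This gives the stated $\mathsf Q$. The second equation of (17) then gives the stated $\mathsf P^+$.

By (1) and the Jacobi triple product,
$$\beta^-=\sum_{n,k\ge1\ \mathrm{odd}}\frac1k\,(y^{k/2}+y^{-k/2})\,x^{nk}.$$
So the first equation of (17) gives the stated $\mathsf P^-$, up to a series independent of $y$. The substitution $y^{1/2}\mapsto y^{-1/2}$ fixes $\lambda_{2k}(y)$ for $k\ge1$ and negates $e^{\lambda_0(y)}$. It therefore negates $\mathsf P^-$, and the undetermined series is zero. ∎
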